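\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\ub}{ub}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Subspaces of spaces with unconditional bases]
{Subspaces of Banach spaces with unconditional bases: the general case and
the best constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an intrinsic condition on an arbitrary separable Banach space which is
equivalent to its embeddability into a space with an unconditional basis, and
which determines the best constant of the embedding. For reflexive spaces this
constant is shown to equal the constant in the unconditional tree property,
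which makes the theorem of Johnson and Zheng sharp. We also prove the
conjecture of Cowell and Kalton that (au) implies (au$^*$) for separable spaces
not containing $\ell_1$. Such a space therefore embeds into a space with an
unconditional basis if and only if it has an equivalent norm with (au). An
example shows that this equivalence fails for spaces containing $\ell_1$.
\end{abstract}

\maketitle

\section{Introduction}

A problem going back to the 1970's asks for an intrinsic description of the
Banach spaces which embed into a space with an unconditional basis. Johnson and
Zheng \cite{JZ1} solved it for separable reflexive spaces: the condition is the
unconditional tree property (UTP), which requires every normalized weakly null
tree to have an unconditional branch. James' space shows that the UTP does not
suffice without reflexivity. In \cite{JZ2} the same authors characterized the
subspaces of spaces with a shrinking unconditional basis by the corresponding
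property of weak$^*$ null trees in the dual, and Schlumprecht \cite{S} gave
another proof. Cowell and Kalton \cite{CK} showed that a separable space embeds
almost isometrically into spaces with shrinking $1$-unconditional bases if and
only if it has property (au$^*$), an asymptotic symmetry of the dual norm. All
the spaces covered by these characterizations have separable duals. Three
questions remain.
\begin{itemize}
\item[(a)] What is the condition for a general separable space?
\item[(b)] How does the best embedding constant depend on the constant in the
tree property?
\item[(c)] Is it enough to assume the asymptotic symmetry (au) of the norm of
the space itself?
\end{itemize}

We answer all three. For (a), the condition is that a vector which is locally a
signed sum of $x_1,\dots,x_m$ has norm at most $K\sum\|x_i\|$. The best $K$ is
exactly the best embedding constant (Theorem~\ref{general}). The case $m=1$ of
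this inequality corresponds to the unconditionality of skipped blocks, on which
\cite{JZ1} is based. The proof is a duality argument. For (b), we deduce that
the two constants are equal, both in the setting of \cite{JZ1} and in that of
\cite{JZ2} (Theorems~\ref{sharp} and~\ref{list}). To our knowledge, a sharp
result was previously available only in the almost isometric case \cite{CK}.

Concerning (c), Cowell and Kalton conjectured in the introduction of \cite{CK}
that (au) and (au$^*$) are equivalent for separable spaces not containing
$\ell_1$. They proved this under the stronger assumption of the weak
alternating Banach--Saks property. The analogous statement for properties (M)
and (M$^*$) is due to Kalton and Werner \cite{KW}. We prove the conjecture in
Theorem~\ref{conjecture}.

One might then hope that the existence of an equivalent norm with (au), which
is always necessary, answers (a) as well. In the last section we disprove this
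with a separable dual space having the Schur property. The same space shows
that our condition for (a) cannot be restricted to any fixed number $m$ of
vectors.

As in \cite{CK}, the scalars are real. The space $X$ is always infinite
dimensional, and subspaces are closed. Unexplained notation follows \cite{LT}.

\section{Main results}

A sequence $(x_i)$ is $C$-unconditional if
$\|\sum\epsilon_ia_ix_i\|\le C\|\sum a_ix_i\|$ for all finitely supported
scalars $(a_i)$ and all signs $(\epsilon_i)$. We write $\ub(X)$ for the infimum
of those $K$ for which $X$ is $K$-isomorphic to a subspace of a space with a
$1$-unconditional basis. Thus $X$ embeds into a space with an unconditional
basis if and only if $\ub(X)<\infty$.

\begin{definition}
A \emph{window system} in a separable space $X$ consists of finite dimensional
subspaces $\{0\}=E_0\subset E_1\subset\cdots$ with dense union and finite
codimensional subspaces $W_1,W_2,\dots$. A vector $x$ is \emph{locally a signed
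sum} of $x_1,\dots,x_m$ if there are signs $\epsilon_{i,n}$ such that
\begin{equation}\label{local}
x-\sum_{i=1}^m\epsilon_{i,n}x_i\in E_{n-1}+W_n\qquad(n=1,2,\dots).
\end{equation}
The system is \emph{$K$-unconditional} if, for every $m$, this implies
$\|x\|\le K\sum_{i=1}^m\|x_i\|$.
\end{definition}

\begin{remark}
Suppose that $(F_n)$ is a finite dimensional decomposition (FDD) of $X$, and
take $E_n=F_1\oplus\dots\oplus F_n$ and $W_n=[F_j]_{j>n+1}$. Then \eqref{local}
says that $x$ and $\sum_i\epsilon_{i,n}x_i$ have the same component in
$F_n\oplus F_{n+1}$. For $m=1$ it says that $x$ is obtained from $x_1$ by
changing the signs of skipped blocks.
\end{remark}

We pass from FDDs to bases by the following result of Cowell and Kalton
\cite[Propositions 3.3 and 3.4]{CK}. Its isomorphic form goes back to
\cite[Theorem 1.g.5]{LT} and \cite{FJT}.

\begin{lemma}\label{basis}
Let $X$ be a subspace of a space with a $1$-unconditional FDD and let
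$\delta>0$. Then $X$ is $(1+\delta)$-isomorphic to a subspace of a space $Z$
with a $1$-unconditional basis. If $X$ does not contain $\ell_1$, the basis can
be taken shrinking. If $X$ is reflexive, $Z$ can be taken reflexive.
\end{lemma}

In the next proof the superspace is normed by unconditionally bounded series of
functionals. Related constructions are found in \cite{PW} and
\cite[Section 3]{S}. There the required series come from an expansion of the
identity or from a shrinking coordinate system. Here they come from the
Hahn--Banach theorem.

\begin{theorem}\label{general}
For every separable Banach space $X$,
\[
\ub(X)=\inf\{K: X\text{ has a $K$-unconditional window system}\}.
\]
In particular, $X$ embeds into a space with an unconditional basis if and only
if it has a $K$-unconditional window system for some $K$.
\end{theorem}

\begin{proof}
Let $(E_n,W_n)$ be $K$-unconditional. The spaces
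$G_n=(E_{n-1}+W_n)^\perp\subset X^*$ are finite dimensional. Let $\mathcal K$
be the set of finitely supported sequences $(f_n)$ with $f_n\in G_n$ and
$\|\sum\epsilon_nf_n\|\le1$ for all signs. Let $Z$ be the completion of the
finitely supported sequences $(z_n)$, $z_n\in G_n^*$, under the norm
\[
\|(z_n)\|=\sup\Big\{\sum z_n(f_n):(f_n)\in\mathcal K\Big\}.
\]
The nonzero spaces $G_n^*$ form a $1$-unconditional FDD of $Z$. If $x\in E_N$,
then $Jx=(x|_{G_n})_n$ is supported in $[1,N]$, and $\|Jx\|\le\|x\|$. We claim
that $\|x\|\le K\|Jx\|$.

Put $\Delta=\{-1,1\}^N$ and $G=G_1+\dots+G_N$. The families
$(\sum_{n\le N}\epsilon_nf_n)_{\epsilon\in\Delta}$ with $f_n\in G_n$ form a
subspace of $\ell_\infty(\Delta;G)$. Such a family determines the $f_n$, and
the functional sending it to $\sum_{n\le N}f_n(x)$ has norm at most $\|Jx\|$.
Extend this functional to $\ell_\infty(\Delta;G)$ with the same norm. Since
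$G^*$ is isometrically a quotient of $X$, for every $\delta>0$ we obtain
vectors $x_\epsilon\in X$ with $\sum_\epsilon\|x_\epsilon\|\le\|Jx\|+\delta$
and
\[
f(x)=\sum_{\epsilon\in\Delta}\epsilon_nf(x_\epsilon)
\qquad(f\in G_n,\ n\le N).
\]
That is, $x-\sum_\epsilon\epsilon_nx_\epsilon\in E_{n-1}+W_n$ for $n\le N$.
Replace each $x_\epsilon$ by two copies of $x_\epsilon/2$. For $n\le N$ give
both copies the sign $\epsilon_n$, and for $n>N$ give them opposite signs. As
$x\in E_N$, condition \eqref{local} now holds for all $n$. Hence
$\|x\|\le K(\|Jx\|+\delta)$, which proves the claim. So $J$ extends to a
$K$-isomorphic embedding of $X$, and $\ub(X)\le K$ by Lemma~\ref{basis}.

For the reverse inequality, note that window systems are carried along by
isomorphisms. It is therefore enough to treat a subspace $X$ of a space with a
$1$-unconditional basis and to find systems with constants arbitrarily close to
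$1$. Let $(P_l)$ be the basis projections, with $P_0=0$, and let $\delta_n>0$
satisfy $\delta=\sum_{n\ge0}\delta_n<1/2$. Take any $(E_n)$ as in the
definition, and choose $0=l_0<l_1<\cdots$ with
$\|e-P_{l_n}e\|\le\delta_n\|e\|$ for $e\in E_n$. Put
$W_n=X\cap\ker P_{l_n}$ and $R_n=P_{l_n}-P_{l_{n-1}}$.

Assume \eqref{local}, and write $v_n=x-\sum_i\epsilon_{i,n}x_i=e+w$ with
$e\in E_{n-1}$ and $w\in W_n$. Since $P_{l_{n-1}}v_n=P_{l_{n-1}}e$, we have
$\|e\|\le2\|v_n\|$. Hence
$\|R_nv_n\|=\|R_ne\|\le2\delta_{n-1}\|v_n\|$. The operators
$M_i=\sum_n\epsilon_{i,n}R_n$ are isometries, and
$x-\sum_iM_ix_i=\sum_nR_nv_n$. Therefore
\[
\|x\|\le\sum_i\|x_i\|+2\delta\Big(\|x\|+\sum_i\|x_i\|\Big),
\]
and the system is $(1+2\delta)/(1-2\delta)$-unconditional.
\end{proof}

\begin{remark}
In the second half of the proof the spaces $E_n$ are arbitrary, $W_n$ depends
only on $E_1,\dots,E_n$, and $W_n$ may be replaced by any smaller subspace of
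finite codimension. So the condition does not depend on a special choice of
coordinates.
\end{remark}

\begin{definition}
A normalized tree in $X$ is a family $(x_A)\subset S_X$ indexed by the finite
subsets of $\N$, including the empty set. It is weakly null if
$(x_{A\cup\{n\}})_{n>\max A}$ is weakly null for every $A$. Its branches are
the sequences $(x_\emptyset,x_{\{n_1\}},x_{\{n_1,n_2\}},\dots)$ with
$n_1<n_2<\cdots$. The space $X$ has the \emph{$C$-UTP} if every normalized
weakly null tree in $X$ has a $C$-unconditional branch. It has the
\emph{$C$-$w^*$-UTP} if the same holds for normalized weak$^*$ null trees in
$X^*$.
\end{definition}

We next show that no constant is lost in going from trees to embeddings. The
plan is to write each functional, up to a small error, as the sum of a series
whose terms are so far apart that the tree property applies to them. The $n$th
term will annihilate $E_{n-1}+W_n$ for one fixed window system. We use the
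asymptotic games of Odell and Schlumprecht \cite{OS} and a form of Johnson's
``killing the overlap'' argument \cite{J}; compare \cite[Lemma 3.1]{S}.

\begin{theorem}\label{sharp}
If $X^*$ is separable and $X$ has the $C$-$w^*$-UTP, then $\ub(X)\le C$.
\end{theorem}

\begin{proof}
Consider the following game. The first player picks $g_1\in S_{X^*}$, the
second picks a finite dimensional $F_1\subset X$, the first picks
$g_2\in S_{X^*}\cap F_1^\perp$, and so on. The first player wins if some
$(g_1,\dots,g_r)$ is not $C$-unconditional. The game is open, so it is
determined \cite{GS}. Suppose the first player had a winning strategy. Take
increasing finite dimensional spaces $V_n\subset X$ with dense union, and let
$g_{\{n_1<\dots<n_r\}}$ be the move prescribed after the replies
$V_{n_1},\dots,V_{n_r}$. This is a weak$^*$ null tree with no $C$-unconditional
branch. So the second player has a winning strategy. Call $(g_1,\dots,g_r)$
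\emph{admissible} if it occurs in a play following this strategy, and let
$F(g_1,\dots,g_r)$ be the reply. Admissible sequences are $C$-unconditional.

Fix $0<\delta<1/10$, and put $\delta_n=2^{-n}\delta$ and $E_0=\{0\}$. We choose
$E_1,H_1,D_1,E_2,H_2,D_2,\dots$, in this order, so that
\begin{itemize}
\item[(i)] $E_k\subset X$ and $H_k\subset X^*$ are increasing finite
dimensional subspaces with dense unions;
\item[(ii)] every functional on $E_k$ has an extension in $H_k$ of at most
twice its norm, and $\|h\|\le(1+\delta)\|h|_{E_{k+1}}\|$ for $h\in H_k$;
\item[(iii)] $D_k$ is a finite subset of $S_{H_k}$ and, for $0\le l\le k$, the
set $D_k\cap E_l^\perp$ is a $\delta_k$-net in the unit sphere of
$H_k\cap E_l^\perp$;
\item[(iv)] $E_{k+1}\supset F(g_1,\dots,g_r)$ for every admissible sequence of
length $r\le k$ with terms in $D_1\cup\dots\cup D_k$.
\end{itemize}
The functions $d_k(\phi)=\min_{h\in H_k}\|(\phi-h)|_{E_{k+1}}\|$ are weak$^*$
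continuous, and they tend to $0$ pointwise by (i). By compactness there are
integers $0=N_{-1}=N_0<N_1<\cdots$ such that for every $\phi\in B_{X^*}$ and
$n\ge1$, some $k_n\in(N_{n-1},N_n]$ satisfies $d_{k_n}(\phi)<\delta_n$. Our
window system is
\[
E_n'=E_{N_{n-1}},\qquad W_n=(H_{N_n})_\perp .
\]

Let $\phi\in S_{X^*}$. Take $k_n$ as above and $h_n\in H_{k_n}$ with
$\|(\phi-h_n)|_{E_{k_n+1}}\|<\delta_n$. By (ii), $\|h_n\|\le(1+\delta)^2$, and
so $h_n\to\phi$ weak$^*$. Put $u_1=h_1$. For $n\ge2$, the restriction of
$h_n-h_{n-1}$ to $E_{k_{n-1}+1}\subset E_{k_n}$ has norm at most $3\delta_n$.
By (ii) there is
\[
u_n\in H_{k_n}\cap E_{k_{n-1}+1}^\perp
\quad\text{with}\quad\|u_n-(h_n-h_{n-1})\|\le6\delta_n.
\]
In particular $\|u_n\|\le4$. If $u_n=0$, put $f_n=0$. Otherwise use (iii) to
choose $g_n\in D_{k_n}$, annihilating $E_{k_{n-1}+1}$ when $n\ge2$, so that
$f_n=\|u_n\|g_n$ satisfies $\|f_n-u_n\|\le4\delta_{k_n}\le4\delta_n$. By (iv)
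and induction, the initial segments of the sequence of chosen $g_n$ are
admissible. Hence, for all $r$ and all signs,
\[
\Big\|\sum_{n\le r}f_n-h_r\Big\|\le10\delta,\qquad
\Big\|\sum_{n\le r}\epsilon_nf_n\Big\|\le C(1+13\delta).
\]
Moreover, $f_n$ annihilates $E_{n-1}'+W_n$.

Now let $x$ be locally a signed sum of $x_1,\dots,x_m$, and apply this to a
$\phi$ with $\phi(x)=\|x\|$. We get
\[
h_r(x)-10\delta\|x\|\le\sum_{n\le r}f_n(x)
=\sum_i\sum_{n\le r}\epsilon_{i,n}f_n(x_i)\le C(1+13\delta)\sum_i\|x_i\|.
\]
Letting $r\to\infty$, we see that the system is
$C(1+13\delta)/(1-10\delta)$-unconditional. Theorem~\ref{general} completes the
proof.
\end{proof}

We turn to the conjecture of Cowell and Kalton.

\begin{definition}
A separable space $X$ has \emph{(au)} if for every $x\in X$ and $\delta>0$
there is a finite codimensional $W\subset X$ with
$\|x-w\|\le(1+\delta)\|x+w\|$ for $w\in W$. Equivalently,
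$\|x+u_\alpha\|-\|x-u_\alpha\|\to0$ for every $x$ and every bounded weakly null
net $(u_\alpha)$; see \cite[Section 2]{CK}. The same condition for weakly null
sequences is Sims' property \emph{WORTH} \cite{Si}. Finally, $X$ has
\emph{(au$^*$)} if $\|f+h_n\|-\|f-h_n\|\to0$ for every $f\in X^*$ and every
weak$^*$ null sequence $(h_n)$ in $X^*$.
\end{definition}

We use a weak$^*$ version of the types of Krivine and Maurey \cite{KM}. By a
\emph{type} we mean a function on $X^*$ of the form
\[
\sigma(f)=\lim_{i,\mathcal U}\|f+h_i\|,
\]
where $(h_i)$ is a bounded family in $X^*$ which tends weak$^*$ to $0$ along
the ultrafilter $\mathcal U$. A type is convex and $1$-Lipschitz, and
$\sigma(f)\ge\|f\|$. Its reflection
$\check\sigma(f)=\sigma(-f)=\lim_{i,\mathcal U}\|f-h_i\|$ is a type. If $(k_n)$
is a weak$^*$ null sequence and $\mathcal V$ is a free ultrafilter on $\N$,
then $f\mapsto\lim_{n,\mathcal V}\sigma(f+k_n)$ is also a type, defined by the
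product ultrafilter.

To obtain (au$^*$) it suffices to show that $\check\sigma=\sigma$ for every
type. The next lemma gives such a symmetry after a weak$^*$ null perturbation
of $f$. We then remove the perturbation by an extremal argument.

\begin{lemma}\label{both}
Let $X$ be a separable space with (au) which does not contain $\ell_1$. For
every type $\tau$ and every $f\in X^*$ there is a weak$^*$ null sequence
$(l_j)$ with
\[
\limsup_j\max\{\tau(f+l_j),\check\tau(f+l_j)\}\le\tau(f).
\]
\end{lemma}

\begin{proof}
We first show that for every type $\rho$, every $g\in X^*$, every finite
dimensional $E\subset X$ and every $\delta>0$,
\begin{equation}\label{reflect}
\text{there is $g'\in X^*$ with $g'|_E=g|_E$ and }
\check\rho(g')\le(1+\delta)\rho(g).
\end{equation}
By (au) and compactness \cite[Lemma 2.1]{CK}, there is a finite codimensional
$W$ with $\|e-w\|\le(1+\delta)\|e+w\|$ for $e\in E$ and $w\in W$. In particular
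$E\cap W=\{0\}$. Let $\rho$ be given by $(h_i)$ and $\mathcal U$. By the
Hahn--Banach theorem there is $\psi_i\in X^*$, equal to $g+h_i$ on $E$ and to
$-(g+h_i)$ on $W$, with $\|\psi_i\|\le(1+\delta)\|g+h_i\|$. The bounded family
$(\psi_i+h_i)$ lies in the finite dimensional affine space $W^\perp-g$. So it
converges in norm along $\mathcal U$ to some $g'$. Then $g'|_E=g|_E$ and
$\check\rho(g')=\lim_{i,\mathcal U}\|\psi_i\|$, which gives \eqref{reflect}.

Now fix a finite dimensional $E\subset X$ and $r>\tau(f)$, and consider
\[
A=\{g:g|_E=f|_E,\ \tau(g)<r\},\qquad
A'=\{g:g|_E=f|_E,\ \check\tau(g)<r\}.
\]
These sets are bounded and convex, and $f\in A$. Apply \eqref{reflect} to
$\tau$ and to $\check\tau$, with arbitrary finite dimensional spaces containing
$E$. It shows that $A$ and $A'$ have the same weak$^*$ closure $L$, a nonempty
weak$^*$ compact set.

We claim that the norm distance between $A$ and $A'$ is zero. Otherwise there
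is $\xi\in X^{**}$ with $\inf_A\xi>\sup_{A'}\xi$, and then $\xi|_L$ has no
point of weak$^*$ continuity. But $X$ is separable and does not contain
$\ell_1$, so by the theorem of Odell and Rosenthal \cite{OR}, $\xi$ is the
weak$^*$ limit of a sequence in $X$. Thus $\xi|_L$ is of the first Baire class
and has a point of continuity. This proves the claim.

Take increasing finite dimensional spaces $E_j$ with dense union. The claim,
with $E=E_j$ and $r=\tau(f)+1/j$, gives $l_j\in E_j^\perp$ such that
$\tau(f+l_j)$ and $\check\tau(f+l_j)$ are both less than $\tau(f)+2/j$. The
sequence $(l_j)$ is bounded, and hence weak$^*$ null.
\end{proof}

\begin{theorem}\label{conjecture}
For a separable Banach space $X$ which does not contain $\ell_1$, the
properties WORTH, (au) and (au$^*$) are equivalent.
\end{theorem}

\begin{proof}
Property (au$^*$) implies (au) by \cite[Proposition 2.3]{CK}, and (au) implies
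WORTH. By a theorem of Rosenthal \cite{R}, in a separable space not containing
$\ell_1$ every point in the weak closure of a bounded set is the weak limit of
a sequence from that set. Applied to the terms of a net for which
$\big|\|x+u_\alpha\|-\|x-u_\alpha\|\big|$ is bounded away from zero, this shows
that WORTH implies (au).

Assume (au). Fix a type $\sigma$ and $f\in X^*$. We prove that
$\check\sigma(f)\le\sigma(f)$; equality then follows by applying this to
$\check\sigma$. Since $\check\sigma$ is convex and continuous, there is
$\xi\in X^{**}$ with
\begin{equation}\label{subgradient}
\check\sigma(f+g)\ge\check\sigma(f)-\xi(g)\qquad(g\in X^*).
\end{equation}
Let $\mathcal S$ be the set of weak$^*$ null sequences $(k_n)$ such that
$\limsup\sigma(f+k_n)\le\sigma(f)$ and $\lim\xi(k_n)$ exists. Let $M$ be the
supremum of these limits. It is finite because
$\limsup\|k_n\|\le\sigma(f)+\|f\|$, and $M\ge0$ because $\mathcal S$ contains
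the zero sequence.

Let $\eta>0$ and choose $(k_n)\in\mathcal S$ with $a=\lim\xi(k_n)>M-\eta$. For
a free ultrafilter $\mathcal V$ on $\N$, consider the types
\[
\tau(g)=\lim_{n,\mathcal V}\sigma(g+k_n),\qquad
\check\tau(g)=\lim_{n,\mathcal V}\check\sigma(g-k_n).
\]
We have $\tau(f)\le\sigma(f)$. Let $(l_j)$ be given by Lemma~\ref{both} for
$\tau$ and $f$. Passing to a subsequence, we may assume that $b=\lim\xi(l_j)$
exists. Choose $n_1<n_2<\cdots$ with
\[
\sigma(f+l_j+k_{n_j})\le\tau(f+l_j)+\frac1j,\qquad
\check\sigma(f+l_j-k_{n_j})\le\check\tau(f+l_j)+\frac1j.
\]
The first inequality shows that $(l_j+k_{n_j})\in\mathcal S$. So $a+b\le M$,
and hence $b<\eta$. The second inequality and \eqref{subgradient} give
\[
\sigma(f)\ge\limsup_j\check\sigma(f+l_j-k_{n_j})
\ge\check\sigma(f)-b+a\ge\check\sigma(f)-2\eta.
\]
Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

For spaces not containing $\ell_1$ our results combine as follows. The
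equivalence of (a) and (f) is the sharp form of the theorem of \cite{JZ1}.

\begin{theorem}\label{list}
Let $X$ be a separable Banach space which does not contain $\ell_1$, and let
$1\le C<\infty$. The following are equivalent.
\begin{itemize}
\item[(a)] $\ub(X)\le C$.
\item[(b)] For every $K>C$, $X$ is $K$-isomorphic to a subspace of a space with
a shrinking $1$-unconditional basis.
\item[(c)] For every $K>C$, $X$ is $K$-isomorphic to a space with WORTH.
\item[(d)] $X^*$ is separable and $X$ has the $K$-$w^*$-UTP for every $K>C$.
\item[(e)] For every $K>C$, $X$ has a $K$-unconditional window system.
\end{itemize}
If $X$ is reflexive, the space in (b) can be taken reflexive, and the
conditions are also equivalent to
\begin{itemize}
\item[(f)] $X$ has the $K$-UTP for every $K>C$.
\end{itemize}
\end{theorem}

\begin{proof}
Theorem~\ref{general} gives (a)$\Leftrightarrow$(e), and Theorem~\ref{sharp}
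gives (d)$\Rightarrow$(a). Lemma~\ref{basis} gives (a)$\Rightarrow$(b) and its
reflexive version. By a gliding hump argument, a subspace of a space with a
$1$-unconditional basis has WORTH and has the $K$-UTP for all $K>1$. This gives
(b)$\Rightarrow$(c) and (a)$\Rightarrow$(f).

For (c)$\Rightarrow$(d), let $Y$ be isomorphic to $X$ and have WORTH. By
Theorem~\ref{conjecture}, $Y$ has (au$^*$). By
\cite[Lemma 2.1 and Proposition 2.2]{CK}, $Y^*$ is then separable, and for
every finite dimensional $H\subset Y^*$ and $\delta>0$ there is a finite
dimensional $E\subset Y$ with $\|h-g\|\le(1+\delta)\|h+g\|$ for $h\in H$ and
$g\in E^\perp$. Let a normalized weak$^*$ null tree and numbers $\delta_j>0$ be
given. Choose inductively a branch $(g_j)$ and functionals $g_j'$ with
$\|g_j-g_j'\|<\delta_j$, so that for each $i<j$ the functional $g_j'$
annihilates the space $E$ associated with $[g_1',\dots,g_i']$ and $\delta_i$.
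Up to a global sign, every change of signs is a composition of sign reversals
of distinct tails. So $(g_j')$ is $\prod(1+\delta_j)$-unconditional. By the
principle of small perturbations, $Y$ has the $K$-$w^*$-UTP for all $K>1$, and
(d) follows.

Finally, let $X$ be reflexive and satisfy (f). Then $X^*$ has the
$K$-$w^*$-UTP for all $K>C$, so $\ub(X^*)\le C$ by Theorem~\ref{sharp}. Hence
$X^*$ has the $K$-UTP for all $K>C$, and this is (d) for $X$.
\end{proof}

\section{Example}

The example below shows that the hypothesis on $\ell_1$ is needed for the
implication from (c) to (a) in Theorem~\ref{list}, even if WORTH is
strengthened to (au) and only an isomorphic embedding is sought. It also shows
that the constant in Theorem~\ref{general} must be independent of $m$.

\begin{theorem}\label{example}
There is a separable dual space $X$ with the Schur property and a window system
$(E_n,W_n)$ in $X$ such that
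\begin{itemize}
\item[(a)] $\|e+w\|=\|e-w\|$ for $e\in E_n$ and $w\in W_n$, and $X$ has (au);
\item[(b)] if $x$ is locally a signed sum of $x_1,\dots,x_m$, then
$\|x\|\le2^{m+2}\sum\|x_i\|$;
\item[(c)] $X$ does not embed into a space with an unconditional basis.
\end{itemize}
\end{theorem}

Like the examples in \cite{OS} and \cite{JZ1}, $X$ is a sum of spaces $X_d$
with James type norms on trees of finite height. The obstruction is different,
however. Any embedding of $X_d$ into a space with a $1$-unconditional basis
will produce $d+1$ almost disjointly supported sequences. The signs within all
of them can then be changed simultaneously at a cost of order $\sqrt d$, by
Khintchine's inequality. In $X_d$ the cost is of order $d$.

Fix $d\ge1$ and put $N=2^d$. For $0\le k\le d$ let $\cD_k$ be the partition of
$\{1,\dots,N\}$ into intervals of length $2^k$, and let $\cD=\bigcup_k\cD_k$.
The letters $Q$ and $I$ always denote members of $\cD$, and we write
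$Q=[a_Q,b_Q]$. Let
\[
\Gamma_d=\{(Q,s):Q\in\cD,\ s\in\N^{b_Q}\},
\]
and let $e_{Q,s}$ be the unit vectors of $\ell_1(\Gamma_d)$. We denote by $s|j$
the first $j$ terms of a sequence $s$. For $x\in\ell_1(\Gamma_d)$ and
$\beta\in\N^N$ put
\[
c_Q^\beta(x)=x(Q,\beta|b_Q),\qquad
r_Q^\beta(x)=\sum\big\{|x(Q,s)|:s|a_Q=\beta|a_Q,\ s\ne\beta|b_Q\big\}.
\]
If $\cA\subset\cD$ is a family of pairwise disjoint intervals, possibly empty,
let $\hat\cA$ consist of all $Q$ contained in a member of $\cA$. Define
\[
p_{\beta,\cA}(x)=\sum_{I\in\cA}\Big|\sum_{Q\subset I}c_Q^\beta(x)\Big|
+\sum_{Q\notin\hat\cA}r_Q^\beta(x),\qquad
p(x)=\sup_{\beta,\cA}p_{\beta,\cA}(x).
\]
No coordinate occurs twice in $p_{\beta,\cA}$, so $p(x)\le\|x\|_1$. Let $X_d$
be $\ell_1(\Gamma_d)$ with the equivalent norm
\[
\|x\|=p(x)+\frac{\|x\|_1}{d+1},
\]
and let $X=(\sum_dX_d)_{\ell_1}$. The norm of $X_d$ is lower semicontinuous for
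coordinatewise convergence, so it is a dual norm. Hence $X$ is a separable dual
space. As an $\ell_1$ sum of Schur spaces, it has the Schur property.

In the $d$th summand, define the height of a finite sequence $s$ by
$\hgt(s)=\max\{d,s_1,s_2,\dots\}$. Let $E_n$ be spanned by the vectors
$e_{Q,s}$, from all summands, with $\hgt(s)\le n$. Let $W_n$ consist of those
$w\in X$ which satisfy, in every summand and for every $Q$,
\begin{equation}\label{W}
\begin{aligned}
w(Q,s)&=0&&\text{if }\hgt(s)\le n,\\
\sum_{s|a_Q=t}w(Q,s)&=0&&\text{if }t\in\N^{a_Q}\text{ and }\hgt(t)\le n.
\end{aligned}
\end{equation}
These are finitely many conditions, so $(E_n,W_n)$ is a window system.

\begin{proof}[Proof of Theorem~\ref{example}(a)]
It suffices to prove the identity in one summand $X_d$, and we may assume
$d\le n$, since otherwise $e$ vanishes there. As $e$ and $w$ have disjoint
supports, the seminorms $\|\cdot\|_1$ and $r_Q^\beta$ take the same values at
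$e+w$ and $e-w$.

Fix $\beta$ and $\cA$. Let $j$ be the first index with $\beta_j>n$, or $j=N+1$
if there is none. If $b_Q<j$ then $c_Q^\beta(w)=0$, and if $b_Q\ge j$ then
$c_Q^\beta(e)=0$. Say that $Q$ is \emph{cut} if $a_Q<j\le b_Q$. For such $Q$,
\eqref{W} with $t=\beta|a_Q$ gives
\[
|c_Q^\beta(e+w)|=|c_Q^\beta(w)|\le r_Q^\beta(w)\le r_Q^\beta(e-w).
\]
Let $\cA'$ consist of the maximal uncut members of $\hat\cA$. Subintervals of
uncut intervals are uncut, so $\widehat{\cA'}$ is the set of all uncut members
of $\hat\cA$. Each $I'\in\cA'$ lies in $[1,j-1]$ or in $[j,N]$, so
$|\sum_{Q\subset I'}c_Q^\beta|$ takes the same value at $e+w$ and $e-w$. Thus,
for $I\in\cA$,
\[
\Big|\sum_{Q\subset I}c_Q^\beta(e+w)\Big|\le
\sum_{\substack{I'\in\cA'\\I'\subset I}}
\Big|\sum_{Q\subset I'}c_Q^\beta(e-w)\Big|
+\sum_{\substack{Q\subset I\\Q\text{ cut}}}r_Q^\beta(e-w).
\]
Summing, we get $p_{\beta,\cA}(e+w)\le p_{\beta,\cA'}(e-w)$. By symmetry
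$p(e+w)=p(e-w)$, and the identity follows.

Given $x\ne0$ in $X$ and $\delta>0$, choose $n$ and $e\in E_n$ with
$\|x-e\|\le\delta\|x\|/2$, and let $f$ be a norming functional of $x$. For
$w\in W_n\cap\ker f$ we have $\|x\|\le\|x+w\|$, and so
\[
\|x-w\|\le\|x+w\|+\delta\|x\|\le(1+\delta)\|x+w\|.
\]
Hence $X$ has (au).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}(b)]
Again we work in one summand. Put $\epsilon_n=(\epsilon_{i,n})_{i\le m}$ and
$v_n=x-\sum_i\epsilon_{i,n}x_i$. Since $v_n\in E_{n-1}+W_n$, we have
$v_n(Q,s)=0$ when $\hgt(s)=n$, and
\begin{equation}\label{tail}
\sum\{v_n(Q,s):s|a_Q=t,\ \hgt(s)\ge n\}=0\quad\text{when }\hgt(t)\le n.
\end{equation}
The first fact gives $|x|\le\sum_i|x_i|$ coordinatewise, and hence also
$|v_n|\le2\sum_i|x_i|$.

Fix $\beta$ and $\cA$, and let $T_Q=[\hgt(\beta|a_Q),\hgt(\beta|b_Q)]$. For
$n\in T_Q$, \eqref{tail} yields $|c_Q^\beta(v_n)|\le r_Q^\beta(v_n)$. Order
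$\{-1,1\}^m$ linearly and put $\mu_Q=\min\{\epsilon_n:n\in T_Q\}$. Then
\[
\Big|c_Q^\beta(x)-\sum_i\mu_Q(i)c_Q^\beta(x_i)\Big|\le2\sum_ir_Q^\beta(x_i).
\]
Since $\sum_Qr_Q^\beta=p_{\beta,\emptyset}\le p$, it follows that
\begin{equation}\label{pattern}
p_{\beta,\cA}(x)\le\sum_i\sum_{I\in\cA}
\Big|\sum_{Q\subset I}\mu_Q(i)c_Q^\beta(x_i)\Big|+2\sum_ip(x_i).
\end{equation}
If $\mathcal F\subset\hat\cA$ is closed under taking subintervals in $\cD$,
then by considering its maximal members we see that
\[
\sum_{I\in\cA}\Big|\sum_{Q\in\mathcal F,\ Q\subset I}c_Q^\beta(y)\Big|\le p(y)
\qquad(y\in X_d).
\]
Now $Q'\subset Q$ implies $T_{Q'}\subset T_Q$, and so $\mu_{Q'}\ge\mu_Q$. For
each of the $2^m$ values $\nu$, the set $\{Q\in\hat\cA:\mu_Q=\nu\}$ is
therefore the difference of two such families, given by $\mu_Q\ge\nu$ and by
$\mu_Q>\nu$. So the right side of \eqref{pattern} is at most
$(2^{m+1}+2)\sum_ip(x_i)$. Together with $\|x\|_1\le\sum_i\|x_i\|_1$, this
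proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}(c)]
We show that $\ub(X_d)\ge\sqrt{d+1}/15$. Let $Z$ have a $1$-unconditional basis
with basis projections $(P_l)$, and let $J:X_d\to Z$ satisfy
$\|x\|\le\|Jx\|\le K\|x\|$. Put $\eta=1/(d+1)$.

Fix $l$, $Q$ and $t\in\N^{a_Q-1}$. We claim that for all but finitely many $i$,
\begin{equation}\label{small}
\|P_lJe_{Q,s}\|\le2K\eta\quad\text{whenever }s|a_Q=(t,i).
\end{equation}
Otherwise there are sequences $s^1,s^2,\dots$, with distinct $a_Q$th terms,
such that $P_lJe_{Q,s^r}$ converges to a vector of norm at least $2K\eta$. Each
$p_{\beta,\cA}$ involves at most one of the coordinates $(Q,s^r)$. So the
average of $e_{Q,s^1},\dots,e_{Q,s^R}$ has norm at most $1/R+\eta$. Letting
$R\to\infty$ gives $2K\eta\le K\eta$, a contradiction.

Starting from $l_0=0$, we choose $\beta_1,l_1,\dots,\beta_N,l_N$ in turn, and
write $e_Q=e_{Q,\beta|b_Q}$. First choose $\beta_j$ so that \eqref{small} holds
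with $l=l_{j-1}$ and $(t,i)=\beta|j$ for all $Q$ with $a_Q=j$. Then choose
$l_j>l_{j-1}$ so that $\|Je_Q-P_{l_j}Je_Q\|\le K\eta$ for all $Q$ with $b_Q=j$.
The vectors $z_Q=(P_{l_{b_Q}}-P_{l_{a_Q-1}})Je_Q$ satisfy
$\|z_Q-Je_Q\|\le3K\eta$. Since $\sum_Q|Q|=(d+1)N$,
\begin{equation}\label{error}
\sum_Q|Q|\,\|z_Q-Je_Q\|\le3KN.
\end{equation}
For each $k$, the vectors $z_Q$ with $Q\in\cD_k$ are disjointly supported.

Using this $\beta$ and $\cA=\{[1,N]\}$, we find
$\|\sum_Q|Q|e_Q\|\ge(d+1)N$. Hence
\begin{equation}\label{lower}
\Big\|\sum_Q|Q|z_Q\Big\|\ge(d+1)N-3KN.
\end{equation}

Next let $\alpha_Q=\pm1$ alternate along each partition $\cD_k$. For signs
$\theta=(\theta_k)_{k=0}^d$ put
\[
v_\theta=\sum_{k=0}^d\theta_k2^k\sum_{Q\in\cD_k}\alpha_Qe_Q.
\]
We estimate $p_{\gamma,\cA}(v_\theta)$ for arbitrary $\gamma$ and $\cA$. Let
$j$ be the first index with $\gamma_j\ne\beta_j$, or $j=N+1$ if $\gamma=\beta$.
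Then $r_Q^\gamma(v_\theta)$ equals $|Q|$ if $a_Q<j\le b_Q$, and is zero
otherwise. At most one $Q$ of each length contributes, so
$\sum_Qr_Q^\gamma(v_\theta)\le2N$. Also, $c_Q^\gamma(v_\theta)$ is the
coefficient of $e_Q$ if $b_Q<j$, and is zero otherwise. For $I\in\cA$, the
intervals $Q\in\cD_k$ with $Q\subset I$ and $b_Q<j$ are consecutive, and there
are none unless $2^k\le|I|$. As the signs alternate,
\[
\Big|\sum_{Q\subset I}c_Q^\gamma(v_\theta)\Big|
\le\sum_{2^k\le|I|}2^k\le2|I|.
\]
Thus $p(v_\theta)\le4N$ and $\|v_\theta\|\le5N$. By \eqref{error}, the vectors
$y_k=2^k\sum_{Q\in\cD_k}\alpha_Qz_Q$ satisfy $\|\sum_k\theta_ky_k\|\le8KN$ for
every $\theta$.

We now use disjointness, the Cauchy--Schwarz inequality and Khintchine's
inequality with constant $\sqrt2$ \cite{Sz}. Coordinatewise in $Z$, they give
\[
\Big|\sum_Q|Q|z_Q\Big|\le\sum_{k=0}^d|y_k|
\le\sqrt{2(d+1)}\;2^{-d-1}\sum_\theta\Big|\sum_{k=0}^d\theta_ky_k\Big|.
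\]
Taking norms and comparing with \eqref{lower}, we obtain
\[
d+1-3K\le8K\sqrt{2(d+1)}.
\]
So $K\ge\sqrt{d+1}/15$. Since $X$ contains every $X_d$ isometrically,
$\ub(X)=\infty$.
\end{proof}

\begin{thebibliography}{FJT}

\bibitem[CK]{CK} S. R. Cowell and N. J. Kalton, \emph{Asymptotic
unconditionality}, Q. J. Math. \textbf{61} (2010), 217--240. Results are
numbered as in arXiv:0809.2294.

\bibitem[FJT]{FJT} T. Figiel, W. B. Johnson and L. Tzafriri, \emph{On Banach
lattices and spaces having local unconditional structure, with applications to
Lorentz function spaces}, J. Approx. Theory \textbf{13} (1975), 395--412.

\bibitem[GS]{GS} D. Gale and F. M. Stewart, \emph{Infinite games with perfect
information}, Contributions to the Theory of Games II, Ann. of Math. Studies
\textbf{28} (1953), 245--266.

\bibitem[J]{J} W. B. Johnson, \emph{On quotients of $L_p$ which are quotients
of $\ell_p$}, Compositio Math. \textbf{34} (1977), 69--89.

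\bibitem[JZ1]{JZ1} W. B. Johnson and B. Zheng, \emph{A characterization of
subspaces and quotients of reflexive Banach spaces with unconditional bases},
Duke Math. J. \textbf{141} (2008), 505--518.

\bibitem[JZ2]{JZ2} W. B. Johnson and B. Zheng, \emph{Subspaces and quotients of
Banach spaces with shrinking unconditional bases}, Israel J. Math.
\textbf{185} (2011), 375--388.

\bibitem[KW]{KW} N. J. Kalton and D. Werner, \emph{Property $(M)$, $M$-ideals,
and almost isometric structure of Banach spaces}, J. Reine Angew. Math.
\textbf{461} (1995), 137--178.

\bibitem[KM]{KM} J.-L. Krivine and B. Maurey, \emph{Espaces de Banach stables},
Israel J. Math. \textbf{39} (1981), 273--295.

\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach
Spaces I}, Springer, Berlin, 1977.

\bibitem[OR]{OR} E. Odell and H. P. Rosenthal, \emph{A double-dual
characterization of separable Banach spaces containing $\ell^1$}, Israel J.
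Math. \textbf{20} (1975), 375--384.

\bibitem[OS]{OS} E. Odell and Th. Schlumprecht, \emph{Trees and branches in
Banach spaces}, Trans. Amer. Math. Soc. \textbf{354} (2002), 4085--4108.

\bibitem[PW]{PW} A. Pe\l czy\'nski and P. Wojtaszczyk, \emph{Banach spaces with
finite dimensional expansions of identity and universal bases of finite
dimensional subspaces}, Studia Math. \textbf{40} (1971), 91--108.

\bibitem[R]{R} H. P. Rosenthal, \emph{Point-wise compact subsets of the first
Baire class}, Amer. J. Math. \textbf{99} (1977), 362--378.

\bibitem[S]{S} Th. Schlumprecht, \emph{On Zippin's embedding theorem of Banach
spaces into Banach spaces with bases}, Adv. Math. \textbf{274} (2015),
833--880; arXiv:1408.3311.

\bibitem[Si]{Si} B. Sims, \emph{A class of spaces with weak normal structure},
Bull. Austral. Math. Soc. \textbf{49} (1994), 523--528.

\bibitem[Sz]{Sz} S. J. Szarek, \emph{On the best constants in the Khinchin
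inequality}, Studia Math. \textbf{58} (1976), 197--208.

\end{thebibliography}

\end{document}
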